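\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathfrak v}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The optimal domain and the extremal function\\ for Adams' inequality of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every sufficiently large $m$, balls maximize the supremum in the Adams--Moser--Trudinger inequality on $H^m_0(\Omega)$ among all open sets $\Omega\subseteq\R^{2m}$ of given measure. This holds for all exponents up to and including the critical one. Up to null sets there are no other optimal domains, and on a ball the extremal function is unique up to sign. In place of symmetrization, which is not available for $m\ge2$, we use an averaged second variation for a relaxed problem posed on trace-free tensor fields.
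\end{abstract}

\section{Introduction}
Let $m\ge1$ be an integer and let $\Omega\subseteq\R^{2m}$ be a nonempty open set of finite measure. For $\beta>0$ set
$$
S_\beta(\Omega):=\sup\Big\{\int_\Omega e^{\beta u^2}dx\;:\;u\in H^m_0(\Omega),\ \|\Delta^{\frac m2}u\|_{L^2(\Omega)}\le1\Big\},
$$
where $\Delta^{\frac m2}$ means $\nabla\Delta^{\frac{m-1}2}$ if $m$ is odd. Moser \cite{Mos} for $m=1$, and Adams \cite{Ada} for all $m$, proved that
\begin{equation}\label{Adams}
S_\beta(\Omega)\le C(m,\beta)\,|\Omega|\qquad\text{for }\beta\le\beta^*:=(4\pi)^m m!,
\end{equation}
and that $S_\beta(\Omega)=+\infty$ for $\beta>\beta^*$. On smooth bounded domains the critical supremum is attained. This is due to Carleson and Chang \cite{CC} and Flucher \cite{Flu} for $m=1$, to Lu and Yang \cite{LY} for $m=2$, and to DelaTorre and Mancini \cite{DM} for every $m$.

Two questions remain: which domain gives the best constant in \eqref{Adams}, and what are the extremal functions on it? For $m=1$, symmetrization shows that the disk is optimal, and Li and Sun \cite{LiSun} recently gave a computer-assisted proof that its critical extremal is unique up to sign. For $m\ge2$, Chen and Deng \cite{CD} proved that the extremals on a ball are radial and finite in number. To our knowledge neither question has been settled for any $m\ge2$. Rearrangements do not preserve $H^m_0$, and Talenti's comparison principle loses the boundary conditions on the derivatives. We answer both questions for all large $m$. Let $B$ be the unit ball of $\R^{2m}$, and let $\lambda_1(\Omega)$ be the first eigenvalue of $(-\Delta)^m$ on $H^m_0(\Omega)$.

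\begin{trm}\label{main}
There is an integer $m_0$ such that the following holds for every $m\ge m_0$ and $0<\beta\le\beta^*$.
\begin{enumerate}
\item For every open set $\Omega\subseteq\R^{2m}$ of finite positive measure,
$$
\frac{S_\beta(\Omega)}{|\Omega|}\le\frac{S_\beta(B)}{|B|}.
$$
If equality holds, then $\Omega$ is a ball up to a null set.
\item $S_\beta(B)$ is attained by exactly two functions $\pm u_\beta$, and $u_\beta$ is positive and radial.
\item $S_\beta(B)=|B|+\dfrac{\beta}{\lambda_1(B)}\big(1+O((16/27)^m)\big)$, uniformly in $\beta$.
\end{enumerate}
\end{trm}

No regularity, boundedness or connectedness of $\Omega$ is assumed. The proof also covers the limiting problem $\beta\to0$.

\begin{trm}\label{FK}
For $m\ge m_0$ and $\Omega$ as above, $|\Omega|\lambda_1(\Omega)\ge|B|\lambda_1(B)$. If equality holds, then $\Omega$ is a ball up to a null set.
\end{trm}

Thus, at fixed volume, the range $0\le\alpha<\lambda_1(\Omega)$ of the improved Adams inequality of \cite{DM} is smallest for the ball. For the bilaplacian, the minimality of the ball for $\lambda_1$ is Rayleigh's conjecture on clamped plates. Building on Talenti's work \cite{Tal}, it was proved in dimensions two and three in \cite{Nad,AB}, and proofs in higher dimensions have just appeared in \cite{Sur,DSZ1,DSZ2}. These arguments are specific to fourth order operators, and we do not use them. The existence of optimal shapes for higher orders is studied in \cite{Ley}.

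We deform an extremal along the conformal vector fields of concentric spheres and add up the second variations. This way of averaging goes back to Lawson and Simons \cite{LS}. We place the center so that the first variation of a constraint vanishes, as Hersch \cite{Her} and Frank and Lieb \cite{FL} do on the sphere; compare also the reflection arguments of \cite{Lop,Mar}. The deformations fix radial functions, and the sum of the second variations vanishes on integrals of functions of $u$. For an energy of order $s<m$ in $\R^{2m}$ the sum has a useful sign. At the order $s=m$ it does not, and three further steps are needed.

First, we replace $u$ by the trace-free part of $\nabla^3u$ and forget that this tensor is a derivative. The energy of the relaxed problem has order $m-3$, and the sign is restored (Proposition \ref{contr}). The price is that $u$ now depends nonlocally on the unknown. Thanks to a cancellation at tangential frequencies, the resulting error is smaller than the gain by a factor $m^{-1/6}$.

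Secondly, we need to control the nonlinearity at the critical exponent, uniformly in $m$ and $\Omega$. For this we prove a version of \eqref{Adams} with an exponentially small constant (Lemma \ref{small}). It takes the place of blow-up analysis.

Finally, a radial solution of the relaxed problem could live on a union of annuli. We exclude this by a quantitative stability estimate on the ball, which also yields uniqueness.

We have not computed $m_0$, and the case $2\le m<m_0$ of Theorem \ref{main} remains open. We expect the first two statements to hold there as well.

Section \ref{prel} contains the notation, the deformations and a Poincar\'e inequality. Section \ref{relax} introduces the relaxed problem and proves that it has extremals. Section \ref{sym}, the core of the paper, shows that they are radial. In Section \ref{rad} we solve the radial problem and prove both theorems. The Appendix contains some computations with spherical harmonics.

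\section{Preliminaries}\label{prel}
Throughout, $n=2m$ and $m$ is larger than an absolute constant. The positive constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, \emph{do not depend on $m$ or $\beta$}. Repeated indices are summed, $r=|x|$ and $\theta=x/r$. We write $\|h\|_\sigma:=\||\xi|^\sigma\hat h\|_{L^2(\R^n)}$, with the unitary Fourier transform, and $\langle\cdot,\cdot\rangle_\sigma$ for the scalar product. Norms of tensors are computed from their Cartesian components. Functions in $H^m_0(\Omega)$ are extended by zero, so that $\|u\|_m=\|\Delta^{\frac m2}u\|_{L^2}$. Note that $|B|=\pi^m/m!$ and $\beta^*|B|=(2\pi)^n$.

Let $\sigma$ be an integer with $-m<\sigma\le m$. Expand $h\in C^\infty_c(\R^n\setminus\{0\})$ as
$h=(2\pi)^{-1/2}\sum_l\int_\R r^{\sigma-m+i\tau}h_{l,\tau}(\theta)\,d\tau$,
where $h_{l,\tau}$ is a spherical harmonic of degree $l$. For such a harmonic $\eta$,
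\begin{equation}\label{lap}
\Delta(r^\zeta\eta)=(\zeta-l)(\zeta+l+n-2)\,r^{\zeta-2}\eta .
\end{equation}
Hence Plancherel's theorem gives
\begin{equation}\label{mellin}
\|h\|_\sigma^2=\sum_l\int_\R P_\sigma(l,\tau)\|h_{l,\tau}\|^2_{L^2(\Sp)}d\tau,\qquad
P_\sigma:=\prod_{j=0}^{\sigma-1}\big(\tau^2+(l+m-\sigma+2j)^2\big),
\end{equation}
with $P_{-\sigma}:=1/P_\sigma$. Put $\Lambda:=n+l+|\tau|$. By \eqref{A1} and Lemma \ref{ratio}, for fixed $\eps>0$ and $|\sigma|\le(1-\eps)m$,
\begin{equation}\label{comp}
P_{\sigma+1}(l,\tau)\asymp\Lambda^2P_\sigma(l,\tau),\qquad P_\sigma(l+1,\tau)\asymp P_\sigma(l,\tau).
\end{equation}

Radial functions will be regarded as functions of $\rho=r^2$, and their derivatives are taken in $\rho$. The case $l=0$ of \eqref{mellin} reads
\begin{equation}\label{radnorm}
\|u\|_s^2=4^sm|B|\int_0^\infty|u^{(s)}|^2\rho^{s+m-1}d\rho,\qquad0\le s\le m.
\end{equation}
In particular, the map $u\mapsto g_u:=(-\rho)^mu^{(m)}/(m-1)!$ identifies the space $H_{rad}$ of radial functions in $H^m_0(B)$ with $L^2((0,1),dt/t)$, and
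\begin{equation}\label{gu}
\|u\|_m^2=\frac{\beta^*}m\int_0^1g_u^2\,\frac{dt}t,\qquad u(\rho)=\int_\rho^1\Big(1-\frac\rho t\Big)^{m-1}g_u(t)\,\frac{dt}t .
\end{equation}
We set
$$
\lambda:=\min_{u\in H_{rad}\setminus\{0\}}\frac{\|u\|_m^2}{\|u\|_0^2},\qquad\kappa:=\lambda^{1/n},\qquad\vv:=\frac{\beta^*}\lambda .
$$
The test function $(1-\rho)^m$ has energy $\beta^*/2$. Hardy's inequality and interpolation give $\kappa\ge m-1$. Therefore
\begin{equation}\label{vbound}
\vv\ge2m|B|\int_0^1(1-\rho)^{2m}\rho^{m-1}d\rho\ge c^m|B|,\qquad\kappa\asymp m .
\end{equation}

Next we introduce the deformations. Let
$$
L_{ji}:=x_j\partial_i-x_i\partial_j,\qquad T_i:=\theta_jL_{ji}=r\partial_i-\theta_i\,x\cdot\nabla .
$$
Then $\theta_iT_i=0$, $L_{ji}=\theta_jT_i-\theta_iT_j$, and the $L^2$ adjoint of $T_i$ is $T_i^\dagger=-T_i+(n-1)\theta_i$. Moreover $\sum T_i^2=\frac12\sum L_{ji}^2$ is the Laplacian $\Delta_S$ of $\Sp$. Let $\phi_{i,t}$ be the flow of $T_i$. Dots will denote derivatives at $t=0$. If $0\le\mu\in L^1(\R^n)$ and $M_i(t):=\int\mu\circ\phi_{i,t}\,dx$, then
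\begin{equation}\label{mass}
\dot M_i=(n-1)\int\theta_i\,\mu\,dx,\qquad\sum_i\ddot M_i=0 .
\end{equation}
We say that $\mu$ is \emph{centered} if $\dot M_i=0$ for all $i$. This can always be achieved by moving the origin to a minimum point of $a\mapsto\int(|x-a|-|x|)\mu\,dx$.

For a field $Z=(Z_{ji})$ antisymmetric in $j,i$, set $|Z|^2:=\frac12\sum|Z_{ji}|^2$ and
$$
(\iota Z)_i:=\theta_jZ_{ji},\qquad Z^\top:=Z-\theta\wedge\iota Z,\qquad\text{where }(\theta\wedge G)_{ji}:=\theta_jG_i-\theta_iG_j .
$$
Pointwise, $|Z|^2=|\iota Z|^2+|Z^\top|^2$. The following result, proved in the Appendix, says that $\iota$ is a strict contraction in Sobolev norms too, when the order is slightly below $m$.

\begin{prop}\label{contr}
Let $s\in\{m-5,m-3\}$ and $\mathsf E:=x\cdot\nabla+m-s$. For every antisymmetric $Z\in C^\infty_c(\R^n\setminus\{0\})$,
$$
\|Z\|_s^2-\|\iota Z\|_s^2\ge c\Big(n\|r^{-1}Z\|_{s-1}^2+n^2\|r^{-2}\mathsf EZ\|_{s-2}^2+\|r^{-1}\mathsf EZ^\top\|_{s-1}^2\Big).
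$$
\end{prop}

We will use it for nonsmooth functions in the following way. For $0\le s<m$, a change of variables turns $\|h\circ\phi_{i,t}\|_s^2$ into a quadratic form in the functions $r^{|\alpha|-s}\partial^\alpha h$, $|\alpha|\le s$, with coefficients smooth in $(t,\theta)$. By Hardy's inequality it is smooth in $t$, and its derivatives are continuous forms on $H^s$. Since $C^\infty_c(\R^n\setminus\{0\})$ is dense in $H^s$, it suffices to estimate these derivatives on test functions.

We also need two standard compactness facts. Let $h_k$ be bounded in $H^s$, $s\ge1$, with $|\{h_k\ne0\}|\le|B|$ and $\inf\|h_k\|_0>0$. By Lieb's lemma \cite{Lieb}, after translations a subsequence converges weakly and a.e.\ to some $h\ne0$, and $|\{h\ne0\}|\le|B|$. Let $\chi_R=\chi(\cdot/R)$ be a standard cut-off. Rellich's theorem, applied to $h_k-h$, gives
\begin{equation}\label{split}
\limsup_{R\to\infty}\limsup_{k\to\infty}\|(1-\chi_R)h_k\|_s^2\le\limsup_{k\to\infty}\|h_k\|_s^2-\|h\|_s^2 .
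\end{equation}

The point of the next inequality is that its constant is $C$ and not $C^m$.

\begin{prop}\label{poin}
Let $m-5\le s\le m$ and $-6\le\sigma\le s$. If $h\in H^s(\R^n)$ and $|\{h\ne0\}|\le|B|$, then
$$
\kappa^{-\sigma}\|h\|_\sigma\le C\kappa^{-s}\|h\|_s .
$$
\end{prop}
\begin{proof}
We have $|\hat h|^2\le(2\pi)^{-n}|B|\,\|h\|_0^2$. Splitting the frequencies at $|\xi|=cm$, we find
\begin{equation}\label{neg}
\kappa^{-\sigma}\|h\|_\sigma\le C\|h\|_0,\qquad-6\le\sigma\le0 .
\end{equation}
Since $\sigma\mapsto\|h\|_\sigma$ is log-convex, it remains to prove that $\|h\|_s\ge c\kappa^s\|h\|_0$ for $s=m-5$.

Let $Q$ be the supremum of $\|h\|_0^2$ over admissible $h$ with $\|h\|_s=1$, and let $h\ne0$ be a weak limit of a translated maximizing sequence. By \eqref{split}, $Q\le\|h\|_0^2+Q(1-\|h\|_s^2)$. So $h$ maximizes $\|h\|_0/\|h\|_s$, and $|\{h\ne0\}|=|B|$ by scaling. Center $1_{\{h\ne0\}}$. Denote by $E_i$, $N_i$ and $|B|V_i$ the values of $\|\cdot\|_s^2$, $\|\cdot\|_0^2$ and $|\{\,\cdot\ne0\}|$ at $h\circ\phi_{i,t}$. By scaling, $QV_i^{s/m}E_i-N_i\ge0$, with equality at $t=0$. Hence \eqref{mass} gives $\sum\ddot E_i\ge0$. On test functions $\frac12\sum\ddot E_i=\|\iota Lh\|_s^2-\|Lh\|_s^2$. By Proposition \ref{contr}, $Lh=0$, that is, $h$ is radial.

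By \eqref{radnorm}, both squared norms are additive over the components of $\{\rho>0:(h,\dots,h^{(s-1)})\ne0\}$. So we may assume that there is only one component $(a,b)$. As $h\ne0$ a.e.\ on it, $b^m-a^m\le1$. If $b^m\ge2$, then $a^m\ge b^m/2\ge1$ and $b-a\le1/m$. Taylor's formula then gives $\|h\|_s\ge s!\,m^s\|h\|_0\ge\kappa^s\|h\|_0$.

If $b^m\le2$, then $\|h\|_s^2\ge\frac12\lambda^{(s)}\|h\|_0^2$, where $\lambda^{(j)}$ is the first radial eigenvalue of $(-\Delta)^j$ on $H^j_0(B)$. It suffices to show that $\lambda^{(j+1)}\le Cm^2\lambda^{(j)}$ for $s\le j<m$. Let $w$ be an eigenfunction for $\lambda^{(j)}$ and $\tilde w(\rho):=\int_\rho^1w$. Then $\|\tilde w\|_{j+1}\le2\|w\|_j$ by \eqref{radnorm}, and $-\Delta\tilde w=2(x\cdot\nabla w+nw)$. By interpolation, $\|w\|_2\le(\lambda^{(j)})^{1/j}\|w\|_0\le\kappa^2\|w\|_0$. Thus
$n\|w\|_0^2=-\int\tilde w\Delta w\le\kappa^2\|\tilde w\|_0\|w\|_0$, so $\|\tilde w\|_0\ge c\|w\|_0/m$, as required.
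\end{proof}

\section{The relaxed problem and its extremals}\label{relax}
Fix $\gamma\in[0,1]$, which stands for $\beta/\beta^*$, and set
$$
\Phi(t):=\frac{e^{\gamma t^2}-1}\gamma\quad(\Phi(t):=t^2\text{ if }\gamma=0),\qquad\Psi(t):=\Phi(t)-t^2 .
$$
The functions $\Phi(t)/t^2$ and $\Psi''$ are nondecreasing in $|t|$, and $0\le\Psi''\le Ct^2e^{t^2}$.

Let $\mathcal S$ be the space of symmetric trace-free $3$-tensors on $\R^n$, and let $[\,\cdot\,]_\circ$ be the orthogonal projection onto it. One has $|[\xi^{\otimes3}]_\circ|=|\xi|^3/c_n$, where $c_n^2=\frac{n+2}{n-1}$. For a function $u$ and an $\mathcal S$-valued field $W$ define
$$
W_u:=c_n[\nabla^3u]_\circ,\qquad KW:=c_n\Delta^{-3}\dv^3W,\qquad\dv^3W:=\partial_a\partial_b\partial_cW_{abc}.
$$
Then
\begin{equation}\label{K}
KW_u=u,\qquad\|W_u\|_{m-3}=\|u\|_m,\qquad|\widehat{KW}|\le|\xi|^{-3}|\hat W| .
\end{equation}
The relaxed problem is
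$$
\Sigma:=\sup_{W\in\M}\int_{\R^n}\Phi(KW)\,dx,\qquad
\M:=\big\{W\in H^{m-3}(\R^n;\mathcal S):\|W\|_{m-3}^2\le\beta^*,\ |\{W\ne0\}|\le|B|\big\}.
$$
If $|\Omega|=|B|$, $u\in H^m_0(\Omega)$ and $\|u\|_m^2\le\beta^*$, then $W_u\in\M$. In particular $\Sigma\ge\vv$. The dilations $W\mapsto R^3W(R\,\cdot)$ preserve the energy, so
\begin{equation}\label{scale}
\int\Phi(KW)\,dx\le\frac{\|W\|_{m-3}^2}{\beta^*}\,\frac{|\{W\ne0\}|}{|B|}\,\Sigma\qquad\text{whenever }\|W\|_{m-3}^2\le\beta^* .
\end{equation}

We first show that the contribution of $\Psi$ is exponentially small. For $q>2$ let $\vartheta_q:=\frac1q\big(\frac q{q-1}\big)^{q-1}$. Then $\vartheta_q\le\min\{1,e/q\}$, and $\vartheta:=\vartheta_4=16/27$.

\begin{lemma}\label{GN}
If $q>2$ and $(1-\frac1q)m\le\sigma\le m$, then
$$
\|h\|_{L^q}^2\le C_q\,\vartheta_q^{2m/q}\,\vv^{\frac2q-1}\big(\|h\|_0^2+\kappa^{-2\sigma}\|h\|_\sigma^2\big).
$$
\end{lemma}
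\begin{proof}
By Minkowski's inequality we may take $h$ scalar. Let $\mathcal Fh(\eta)=\int he^{-2\pi ix\cdot\eta}dx$. Beckner's sharp Hausdorff--Young inequality \cite{Bec} states that $\|h\|_{L^q}^q\le\vartheta_q^m\|\mathcal Fh\|_{L^{q'}}^q$. The ball $\{2\pi|\eta|\le\kappa\}$ has measure $1/\vv$, so
$$
\int_{\R^n}\big(1+(2\pi|\eta|/\kappa)^{2\sigma}\big)^{-\frac q{q-2}}d\eta=\frac1\vv\int_0^\infty(1+t^{\sigma/m})^{-\frac q{q-2}}dt\le\frac{C_q}\vv .
$$
H\"older's inequality concludes the proof.
\end{proof}

In the next two statements $y=y(\xi):=\kappa^2/|\xi|^2$.

\begin{lemma}\label{small}
Fix $A\ge1$, and let $m$ be large depending on $A$. Assume that
$$
\int\omega\,|\xi|^{2m}|\hat u|^2d\xi\le\beta^*,\qquad\text{where }\omega\ge\max\Big\{1-Ay,\frac{1+y^m}A\Big\}.
$$
Then $\int_{\{|u|>1\}}e^{u^2}dx\le3^{-m}\vv$.
\end{lemma}
\begin{proof}
Here constants may depend on $A$. By Markov's inequality for the Gamma distribution,
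$$
p(\xi):=\frac1{(m-1)!}\int_0^{1/m}t^{m-1}e^{-t|\xi|^2}dt\ge|\xi|^{-2m}\big(1-m^2|\xi|^{-2}\big).
$$
So the positive part of $\omega^{-1}|\xi|^{-2m}-p$ is at most $Cy|\xi|^{-2m}$ where $2Ay\le1$, and at most $A/(|\xi|^{2m}+\lambda)$ elsewhere. Its integral against $\beta^*(2\pi)^{-n}d\xi=d\xi/|B|$ is therefore at most $Cm$. The convolution kernel of $\beta^*p$ is
$$
k(x)=m\int_0^{1/m}e^{-|x|^2/4t}\,\frac{dt}t\le m\log\Big(1+\frac4{m|x|^2}\Big).
$$
By the Cauchy--Schwarz inequality, for $\psi\in L^1\cap L^2$,
\begin{equation}\label{dual}
\Big(\int u\psi\,dx\Big)^2\le Cm\|\psi\|_{L^1}^2+\iint k(x-x')|\psi(x)||\psi(x')|\,dx\,dx' .
\end{equation}

Let $s_0:=m^{-m}|B|$, and let $u^*$ be the decreasing rearrangement of $|u|$ on $(0,\infty)$. For $t\ge0$ choose a set $E_t$ of measure $s_0e^{-t}$ on which $|u|\ge v(t):=u^*(s_0e^{-t})$. As $k$ is radially decreasing, the mean of $k(x-\cdot)$ over $E_t$ is at most the mean of $k$ over the centered ball of the same measure. This is at most $t+m\log5+1$. Apply \eqref{dual} to $\psi=\operatorname{sign}(u)\sum_i\alpha_i1_{E_{t_i}}/|E_{t_i}|$, with $\alpha_i\ge0$. For some $\ell_0\le Cm$ we get
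$$
\Big(\sum_i\alpha_iv(t_i)\Big)^2\le\sum_{i,j}\alpha_i\alpha_j\big(\min\{t_i,t_j\}+\ell_0\big)=\max_w\Big(\sum_i\alpha_iw(t_i+\ell_0)\Big)^2,
$$
where $w$ ranges over the functions with $w(0)=0$ and $\int_0^\infty w'^2\le1$. By separation of convex sets, one such $w$ satisfies $w(t_i+\ell_0)\ge v(t_i)$ for all $i$. By weak compactness, one such $w$ satisfies $w(t+\ell_0)\ge v(t)$ for all $t\ge0$.

Moser's lemma \cite{Mos} states that $\int_0^\infty e^{w^2-t}dt\le C$ for these functions. Hence $\int_0^{s_0}e^{(u^*)^2}\le Ce^{\ell_0}s_0$, while $(u^*)^2\le\ell_0$ on $(s_0,\infty)$. By Lemma \ref{GN} and \eqref{vbound},
$$
\int_{\{|u|>1\}}e^{u^2}dx\le Ce^{\ell_0}\big(s_0+\|u\|_{L^q}^q\big)\le C^m\big(m^{-m}+C_q(e/q)^m\big)\vv .
$$
Choose first $q$ and then $m$ large.
\end{proof}

\begin{prop}\label{apriori}
There are absolute constants $p>1$ and $\eps_0>0$ with the following property. Set $\sigma_0:=\lceil(1-\eps_0)m\rceil$ and $[h]^2:=\|h\|_0^2+\kappa^{-2\sigma_0}\|h\|_{\sigma_0}^2$. For $W\in\M$ and $u=KW$,
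\begin{equation}\label{ap1}
[u]^2\le C\vv,\qquad\int\Psi(u)\,dx\le C\vartheta^m\vv .
\end{equation}
If moreover $\|u\|_0^2\ge\vv/2$, then $\int_{\{|u|>1\}}e^{pu^2}dx\le3^{-m}\vv$, and for all $h,h'$
\begin{equation}\label{ap2}
\int\Psi''(u)|h||h'|\,dx\le C\vartheta^m[h][h'],\qquad\int|\Phi'(u)||h|\,dx\le C\vv^{1/2}[h] .
\end{equation}
\end{prop}
\begin{proof}
The measure $d\nu:=|\xi|^{2m-6}|\hat W|^2d\xi$ has mass at most $\beta^*$, and it dominates $|\xi|^{2m}|\hat u|^2d\xi$ by \eqref{K}. Proposition \ref{poin}, with $\sigma=-3$ and $s=m-4$, says that $\int y^md\nu\le C\int y\,d\nu$. Since $Cy\le\frac12y^m+C'\min\{1,y\}$, there is $C_1\ge1$ such that
\begin{equation}\label{low}
\lambda\|u\|_0^2\le\int y^md\nu\le C_1\int\min\{1,y\}\,d\nu\le C_1\beta^* .
\end{equation}
By interpolation this gives the first bound in \eqref{ap1}, whatever $\eps_0$ is. It also shows that Lemma \ref{small} applies with $\omega=1-\frac12\min\{1,y\}+y^m/(2C_1)$. As $\Psi(t)\le Ct^4+1_{\{|t|>1\}}e^{t^2}$, the second bound follows from Lemma \ref{GN} with $q=4$.

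Now let $\|u\|_0^2\ge\vv/2$ and $\delta:=1/(4C_1)$. By \eqref{low}, $\nu(\{y\ge\delta\})\ge\delta\beta^*$. So the weight $\omega=1-\frac121_{\{y\ge\delta\}}+\delta^2y^m$ satisfies $\int\omega\,d\nu\le(1-\delta/4)\beta^*$. Thus Lemma \ref{small} applies to $\sqrt p\,u$, with $p:=(1-\delta/4)^{-1}$.

Define $q\ge4$ by $p^{-1/2}+2/q=1$, and take $\eps_0:=1/q$. We have $\Psi''(u)\le Cu^2+C1_{\{|u|>1\}}e^{\sqrt p\,u^2}$. By H\"older's inequality, the first integral in \eqref{ap2} is at most
$$
C\|u\|_{L^4}^2\|h\|_{L^4}\|h'\|_{L^4}+C(3^{-m}\vv)^{1/\sqrt p}\|h\|_{L^q}\|h'\|_{L^q},
$$
and Lemma \ref{GN} gives the claim. The last bound follows from $|\Phi'(u)|\le(2+\Psi''(u))|u|$.
\end{proof}

By \eqref{ap1}, $\Sigma\le C\vv$, and the condition $\|u\|_0^2\ge\vv/2$ holds whenever $\int\Phi(u)\ge\frac34\vv$.

\begin{prop}\label{exist}
$\Sigma$ is attained. Every extremal satisfies $\|W\|_{m-3}^2=\beta^*$ and $|\{W\ne0\}|=|B|$.
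\end{prop}
\begin{proof}
Let $W_k$ be a maximizing sequence and $u_k=KW_k$. By \eqref{K} and \eqref{neg}, $\|W_k\|_0$ stays away from $0$. So after translations we may assume that $W_k\rightharpoonup W\ne0$ in $H^{m-3}$. Put $u:=KW$ and $e:=\|W\|^2_{m-3}/\beta^*$. Write $u_k=u_k'+u_k''$ with $u_k'':=K(\chi_RW_k)$. By convexity,
$$
\int\Phi(u_k)\le\int_{\{r<R'\}}\Phi(u_k)+\int\Phi(u_k')+\int_{\{r>R'\}}|\Phi'(u_k)||u_k''| .
$$
The first term converges to $\int_{\{r<R'\}}\Phi(u)$, by Proposition \ref{apriori} and Vitali's theorem. For fixed $R$ the sequence $u_k''$ converges in $H^{m-1}$. So, by \eqref{ap2}, the third term tends to $0$ as $R'\to\infty$, uniformly in $k$. The second term is estimated by \eqref{split} and \eqref{scale}. We obtain $\Sigma\le\int\Phi(u)+(1-e)\Sigma$, and $W/\sqrt e$ is an extremal. The last assertion follows from \eqref{scale}.
\end{proof}

\section{Symmetry of the relaxed extremals}\label{sym}
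This section is devoted to the following result.

\begin{prop}\label{big}
Let $W$ be an extremal for $\Sigma$. Then, after a translation, $u=KW$ is radial and $W=W_u$.
\end{prop}

In Section 4.1 we compute the averaged second variation. It is the sum of a gain $\D$ and of an error term involving a nonlocal operator $\B$. In Section 4.2 we estimate $\B$ on homogeneous fields, and in Section 4.3 we compare the two terms.

\subsection{The averaged second variation}
Rotations act on tensor fields with generators $J_{ji}=L_{ji}+A_{ji}$, where
$$
(A_{ji}W)_{abc}=\delta_{aj}W_{ibc}-\delta_{ai}W_{jbc}+\text{the same terms for the indices $b$ and $c$}.
$$
Set $Z_{ji}:=J_{ji}W$ and $\T_i:=\theta_jJ_{ji}$, so that $\T_iW=(\iota Z)_i$. Let $\Pi_{ij}:=\delta_{ij}-\theta_i\theta_j$. Since $(LW)^\top=0$, we have
\begin{equation}\label{Ztop}
Z^\top_{ji}=A^\top_{ji}W,\quad\text{where }A^\top_{ji}:=\Pi_{jj'}\Pi_{ii'}A_{j'i'},\qquad\text{and so }|Z^\top|\le C\sqrt n\,|W| .
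\end{equation}
As for $T_i$, we have $\sum\T_i^\dagger\T_i=-\sum\T_i^2$. Integrating $|Z|^2=|\iota Z|^2+|Z^\top|^2$ then gives
$$
\sum\T_i^2+N=\tfrac12\sum J_{ji}^2,\qquad N=N(\theta):=\tfrac12\sum(A^\top_{ji})^2 .
$$

Let $W$ be an extremal, $u=KW$ and $f=\Phi'(u)$. Consider
$$
W^{i,t}:=e^{t\T_i}\Big(W+\frac{t^2}{2n}NW\Big),\qquad E_i(t):=\frac{\|W^{i,t}\|_{m-3}^2}{\beta^*},\qquad a_i(t):=\int(f\circ\phi_{i,t})\,KW^{i,t}\,dx .
$$
The field $W^{i,t}$ is $W\circ\phi_{i,t}$ multiplied by a matrix which is smooth in $(t,\theta)$. Moreover $\sum_i\ddot W^{i}=\frac12\sum J_{jk}^2W$. So for test fields
$$
\D:=-\frac{\beta^*}2\sum_i\ddot E_i=\|Z\|_{m-3}^2-\|\iota Z\|_{m-3}^2 .
$$
Apply Proposition \ref{contr} to each component, with $\mathsf E=x\cdot\nabla+3$. By density,
\begin{gather}
\D\ge c\big(n\|X_1\|_{m-4}^2+n^2\|X_2\|_{m-5}^2+\|X_3\|_{m-4}^2\big),\label{gain}\\
X_1:=r^{-1}Z,\qquad X_2:=r^{-2}\mathsf EZ,\qquad X_3:=r^{-1}\mathsf EZ^\top.\notag
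\end{gather}
The fields $X_j$ vanish a.e.\ on $\{W=0\}$, so Proposition \ref{poin} applies to them.

After a change of variables, $a_i(t)=\int f\,K_{i,t}W$. Here $K_{i,t}$ is composed of the Jacobian, the inverse of the pull-back of $\Delta^3$, and a differential operator of order three. All coefficients are homogeneous in $x$ and smooth in $(t,\theta)$. By Hardy's inequality, $K_{i,t}:\dot H^{\sigma-3}\to\dot H^\sigma$ is smooth in $t$ for $0\le\sigma<m$. In view of \eqref{ap2}, $a_i$ is smooth. Since $KJ_{ji}=L_{ji}K$, a computation on test functions gives
$$
\sum_i\ddot a_i=2\int f\,\B W\,dx,\qquad\B:=\sum_iT_i^\dagger K\T_i+\Delta_SK .
$$

\begin{lemma}\label{second}
After a translation, $\D\le\lambda\,\big|\int f\,\B W\,dx\big|$.
\end{lemma}
\begin{proof}
Let $\Phi^*$ be the Legendre transform of $\Phi$, so that $\Phi^*(f)=fu-\Phi(u)\ge0$. Center the integrable function $\mu:=\Phi^*(f)+\frac\Sigma{|B|}1_{\{W\ne0\}}$, and let $M_i$ be as in \eqref{mass}. By Young's inequality and \eqref{scale}, applied to $E_i^{-1/2}W^{i,t}$,
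$$
a_iE_i^{-1/2}-M_i\le0,
$$
with equality at $t=0$. Put $a:=\int fu\ge2\Sigma\ge2\vv$. As $\dot M_i=0$, the first order condition is $\dot a_i=a\dot E_i/2$. The second order condition then becomes
$$
\ddot a_i-\tfrac a2\ddot E_i+\tfrac a4\dot E_i^2-\ddot M_i\le0 .
$$
Summing over $i$ and using \eqref{mass}, we get $2\int f\,\B W+a\D/\beta^*\le0$.
\end{proof}

\subsection{The nonlocal term on homogeneous fields}
The operators $K$ and $\B$ commute with $O(n)$ and are homogeneous under dilations. Through \eqref{lap} they act on each term of the expansion used in \eqref{mellin}. Say that a field has \emph{type} $l$ if it lies in the $O(n)$-isotypic component of the spherical harmonics of degree $l$. Being scalar valued, $K$ and $\B$ vanish on all other isotypic components. Moreover $\B$ vanishes on type $0$.

In this subsection and the next, $|\cdot|$ applied to a homogeneous field is its norm in $L^2(\Sp)$. We fix $l\ge1$ and $\zeta\in\mathbb C$ with
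$$
-m-1\le\re\zeta\le\sigma_0+1-m,
$$
and we set $\ell:=l(l+n-2)$ and $\Lambda=n+l+|\im\zeta|$. Note that $cn\le|\zeta|\le\Lambda$.

\begin{lemma}\label{fiber}
Let $W$ be of type $l$ and homogeneous of degree $\zeta-3$. Then $|Z|=\sqrt\ell\,|W|$, $|KW|\le C\Lambda^{-3}|W|$, and
\begin{align}
|\B W|&\le C\sqrt\ell\,\Lambda^{-5}\big(n|Z|+\sqrt n\,\Lambda|Z^\top|\big),\label{B1}\\
|\B W|&\le C\Lambda^{-3}\big(n|\zeta|\Lambda^{-1}+\sqrt n\big)|W| .\label{B2}
\end{align}
\end{lemma}
\begin{proof}
The first identity holds because $\frac12\sum J_{ji}^2=-\ell$ on type $l$. We drop the bounded factor $c_n$. Every tensor below is homogeneous of degree $\zeta+O(1)$, and its components are sums of harmonics of degree $l+O(1)$. So the gradient, and by duality the divergence, act on it with norm at most $C\Lambda$. In particular $v:=\dv^3W$ satisfies $|v|\le C\Lambda^3|W|$.

\emph{Step 1: the factor $\Delta^{-3}$.} By \eqref{lap}, on functions of homogeneity $\zeta-6$ and harmonic degree $l$, the operator $\Delta^{-3}$ is multiplication by $r^6d$, where
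$$
d=d(\ell):=-\prod_{j=0}^2(\ell+z_j)^{-1},\qquad z_j:=-(\zeta-2j)(\zeta-2j+n-2).
$$
Our choice of $\re\zeta$ ensures that $|\ell+z_j|\asymp\Lambda^2$ and $|z_j|\le C|\zeta|^2$. This proves the bound on $KW$. From now on all identities are read on $r=1$.

A vector field $Y$ of type $l$ is a sum $Y_++Y_-$, where $Y_\pm$ has components of degree $l\pm1$. Writing $T^\dagger Y:=T_i^\dagger Y_i$, we have by \eqref{Teta}
$$
T^\dagger Y_+=-l\,\theta\cdot Y_+,\qquad T^\dagger Y_-=(l+n-2)\,\theta\cdot Y_-.
$$
Also $|T^\dagger Y|\le\sqrt\ell\,|Y|$, and $T^\dagger$ vanishes on fields parallel to $\theta$. Let $k:=2l+n-2$, and let $d_\pm:=d(\ell+1\pm k)$ be the multipliers in degree $l\pm1$. Then
$$
T^\dagger\Delta^{-3}Y=\bar d\,T^\dagger Y+d'\,\theta\cdot Y,\qquad\bar d:=\frac{l\,d_++(l+n-2)d_-}k,\quad d':=\frac\ell k(d_--d_+).
$$
With the weights in $\bar d$, the mean of the increments $1\pm k$ is $3-n$. Taylor's formula gives
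\begin{equation}\label{dbar}
\bar d-d=n\,d\sum_{j=0}^2\frac1{\ell+z_j}+O(\Lambda^{-8}),\qquad|d'|\le C\ell\Lambda^{-8}.
\end{equation}

\emph{Step 2: the factor $\dv^3$.} Since $\dv^3Z_{ji}=L_{ji}v$, Leibniz' rule gives $\dv^3\T_iW=T_iv+Y_i$, with
$$
Y_i=3\partial_b\partial_c(\partial_a\theta_j\,Z_{ji,abc})-3\partial_c(\partial_a\partial_b\theta_j\,Z_{ji,abc})+\partial_a\partial_b\partial_c\theta_j\,Z_{ji,abc}.
$$
The pointwise norms of $\nabla^2\theta$ and $\nabla^3\theta$ are $O(\sqrt n)$ and $O(n)$. So the last two terms are $O(\sqrt n\,\Lambda|Z|)$. In the first one, $\partial_a\theta_j=\Pi_{aj}/r$, and thus
$$
\partial_a\theta_j\,Z_{ji,abc}=\mathsf H_{ibc}-\theta_i\mathsf Q_{bc},\qquad
\mathsf H_{ibc}:=r^{-1}Z^\top_{ai,abc},\quad\mathsf Q_{bc}:=r^{-1}(\iota Z)_{a,abc}.
$$
Here $|\mathsf H|\le C\sqrt n\,|Z^\top|$ and $|\mathsf Q|\le\sqrt n\,|Z|$. As $\Pi$ has operator norm one, $\partial_b\partial_c(\theta_i\mathsf Q_{bc})=\theta_i\partial_b\partial_c\mathsf Q_{bc}+O(\Lambda|\mathsf Q|)$. Therefore
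$$
T^\dagger Y=3T_i^\dagger\partial_b\partial_c\mathsf H_{ibc}+O(\sqrt{n\ell}\,\Lambda|Z|),\qquad|Y|\le C\sqrt n\,\Lambda^2|Z| .
$$
Now $\B W=T^\dagger\Delta^{-3}(Tv+Y)-\ell\,d\,v$, and Step 1 yields
\begin{equation}\label{Bform}
\B W=\ell(\bar d-d)v+3\bar d\,T_i^\dagger\partial_b\partial_c\mathsf H_{ibc}+O\big(\sqrt{n\ell}\,\Lambda^{-5}|Z|\big).
\end{equation}
Estimating each term separately gives \eqref{B1}.

\emph{Step 3: the cancellation.} By \eqref{dbar} and $\ell/(\ell+z_j)=1+O(|\zeta|^2\Lambda^{-2})$, the first term of \eqref{Bform} equals $3n\,d\,v$, up to an error allowed in \eqref{B2}. The remainder in \eqref{Bform} is allowed too, because $\sqrt\ell\,|Z|\le\Lambda^2|W|$. For the second term, \eqref{Ztop} gives
$$
r\mathsf H_{ibc}=(n-2)\Pi_{ij}W_{jbc}+\Pi_{ba}\Pi_{ij}W_{ajc}+\Pi_{ca}\Pi_{ij}W_{abj}-\Pi_{bi}\Pi_{aj}W_{ajc}-\Pi_{ci}\Pi_{aj}W_{abj}.
$$
As $W$ is trace-free, $\Pi_{aj}W_{ajc}=-\theta_a\theta_jW_{ajc}$. Hence $r\mathsf H_{ibc}=n\Pi_{ij}W_{jbc}+O(\sqrt n\,|W|)$.

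If $h$ is homogeneous of degree $\zeta'$, then $\dv(\theta h)=(\zeta'+n-1)h/r$. So inserting or removing $\Pi$ in a divergence of one of our tensors $X$ changes it by $O(|\zeta||X|)$. We use this once in $T^\dagger X=-r\dv(\Pi X)$ and once in $\partial_i(r^{-1}\Pi_{ij}W_{jbc})$. Commuting $r^{-1}$ with the derivatives only costs $O(\Lambda^2|W|)$. We obtain
$$
T_i^\dagger\partial_b\partial_c\mathsf H_{ibc}=-\partial_b\partial_c\partial_i\mathsf H_{ibc}+O(n|\zeta|\Lambda^2|W|)=-nv+O\big(n|\zeta|\Lambda^2+\sqrt n\,\Lambda^3\big)|W| .
$$
So the second term of \eqref{Bform} equals $-3n\,d\,v$ up to an allowed error. The two leading terms cancel, which proves \eqref{B2}.
\end{proof}

\subsection{Proof of Proposition \ref{big}}
We write $f=2u+\Psi'(u)$ in Lemma \ref{second} and estimate the two contributions. The bounds below in terms of norms of the $X_j$ are obtained for test fields and extend to $W$ by density.

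To estimate $\int u\,\B W$ we work on the line $\re\zeta=-m$. Let $\eps:=n^{-1/6}$. If $|\zeta|\le\eps\Lambda$, then $l\ge\Lambda/2$ and $|W|\le2|Z|/\Lambda$. By \eqref{B2},
$$
|KW||\B W|\le C\eps n\Lambda^{-8}|Z|^2 .
$$
If $|\zeta|\ge\eps\Lambda$, then \eqref{B1} gives
$$
|KW||\B W|\le C\eps^{-2}\,\frac{|\zeta||Z|}{\Lambda^5}\Big(n\frac{|Z|}{\Lambda^4}+\sqrt n\,\frac{|\zeta||Z^\top|}{\Lambda^4}\Big).
$$
The operator $\mathsf E$ acts on $Z$ and $Z^\top$ as multiplication by $\zeta$. Summing over $l$, integrating, and using \eqref{mellin} and \eqref{comp}, we get
$$
\Big|\int u\,\B W\,dx\Big|\le C\eps n\|X_1\|_{-4}^2+C\eps^{-2}\|X_2\|_{-5}\big(n\|X_1\|_{-4}+\sqrt n\,\|X_3\|_{-4}\big).
$$
By Proposition \ref{poin}, $\lambda\|X\|_{-j}^2\le C\|X\|_{m-j}^2$ for each of the norms on the right. So \eqref{gain} yields
\begin{equation}\label{lin}
\lambda\Big|\int u\,\B W\,dx\Big|\le C\big(\eps+\eps^{-2}n^{-1/2}\big)\D\le Cn^{-1/6}\D .
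\end{equation}

Since $\B W$ has zero mean on spheres, integration by parts gives
$$
\int\Psi'(u)\,\B W\,dx=-\int\Psi''(u)\,h\cdot h'\,dx,\qquad h:=r^{-1}Lu,\quad h':=rL\Delta_S^{-1}\B W .
$$
For homogeneous fields, \eqref{Ztop} and $l|W|\le|Z|$ imply $\Lambda|Z^\top|\le C|\zeta||Z^\top|+C\sqrt n\,|Z|$. Hence, by Lemma \ref{fiber},
$$
|h|\le C\Lambda^{-3}|Z|,\qquad|h'|\le Cn\Lambda^{-5}\big(|Z|+|\zeta||Z^\top|\big).
$$
Let $\sigma\in\{0,\sigma_0\}$. We use these bounds on the lines $\re\zeta=\sigma+1-m$ and $\re\zeta=\sigma-1-m$ respectively, and find
$$
\|h\|_\sigma\le C\|X_1\|_{\sigma-3},\qquad\|h'\|_\sigma\le Cn\big(\|X_1\|_{\sigma-5}+\|X_3\|_{\sigma-5}\big).
$$
Proposition \ref{poin} and \eqref{gain} now give $\lambda[h][h']\le Cn\D$. By \eqref{ap2},
\begin{equation}\label{nonlin}
\lambda\Big|\int\Psi'(u)\,\B W\,dx\Big|\le Cn\vartheta^m\D .
\end{equation}

Lemma \ref{second}, \eqref{lin} and \eqref{nonlin} show that $\D\le\frac12\D$. By \eqref{gain}, $Z=0$, so $W$ is invariant under the action of $SO(n)$. The same is true of $\hat W$. The only tensors in $\mathcal S$ fixed by the stabilizer of $\xi$ are the multiples of $[\xi^{\otimes3}]_\circ$. Hence $\hat W$ is a radial function times $[\xi^{\otimes3}]_\circ$, which means that $W=W_u$ with $u$ radial. \qed

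\section{The radial problem and the proof of Theorem \ref{main}}\label{rad}
For $v\in H_{rad}$ put $\Gamma(v):=\int_{e^{-1/m}}^1g_v\,dt/t$. Let $\G$ be the inverse of $(-\Delta)^m$ on $H_{rad}$. By \eqref{gu}, $g_{\G f}(t)$ is a positive constant times $\int_0^t(1-\rho/t)^{m-1}f\rho^{m-1}d\rho$. So, if $f\ge0$ and $v=\G f$, then $g_v$ is nonnegative and nondecreasing. It follows that
$$
0\le v(\rho)\le(1-\rho)^{m-1}\big(1+m\log\tfrac1\rho\big)\Gamma(v)\le m\rho^{-1}(1-\rho)^{m-1}\Gamma(v),
$$
and by \eqref{vbound},
\begin{equation}\label{Gam}
\|v\|_0^2\le Cm^2\vv\,\Gamma(v)^2 .
\end{equation}

\begin{lemma}\label{gap}
Let $\varphi\ge0$ be a radial eigenfunction for $\lambda$. If $u\in H_{rad}$ is orthogonal to $\varphi$, then $\lambda\|u\|_0^2\le(1-cm^{-6})\|u\|_m^2$.
\end{lemma}
\begin{proof}
Such a $\varphi$ exists because $\G$ preserves positivity. For $f,f'\ge0$, Chebyshev's inequality for monotone functions on $(e^{-1/m},1)$ and \eqref{Gam} give
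\begin{equation}\label{cheb}
\int f\,\G f'\,dx=\langle\G f,\G f'\rangle_m\ge\beta^*\Gamma(\G f)\Gamma(\G f')\ge cm^{-2}\lambda\|\G f\|_0\|\G f'\|_0 .
\end{equation}
Let $\G\psi=\mu\psi$ with $\psi\perp\varphi$, $\|\psi\|_0=\|\varphi\|_0=1$ and $\lambda\mu\ge\frac12$. Since $\G|\psi|\ge\mu|\psi|$, inequality \eqref{cheb} for $|\psi|$ and $\varphi$ gives $\int|\psi|\varphi\ge cm^{-2}$. As $\int\psi_+\varphi=\int\psi_-\varphi$, we obtain $\lambda\|\G\psi_\pm\|_0\ge\int\psi_\pm\varphi\ge cm^{-2}$. By \eqref{cheb} again,
$$
1\ge\lambda\int|\psi|\,\G|\psi|=\lambda\mu+4\lambda\int\psi_+\G\psi_-\ge\lambda\mu+cm^{-6}.\qedhere
$$
\end{proof}

\begin{prop}\label{ball}
The maximum of $\int\Phi(u)$ on $\{u\in H_{rad}:\|u\|_m^2=\beta^*\}$ is attained at a function $U$ which is positive in $B$ and satisfies $g_U\ge0$ and $\Gamma(U)\ge c/m$. For every $u$ in this set,
\begin{equation}\label{stab}
\int\Phi(U)\,dx-\int\Phi(u)\,dx\ge cm^{-7}\lambda^{-1}\min_\pm\|u\pm U\|_m^2 .
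\end{equation}
\end{prop}
\begin{proof}
The supremum is at least $\vv$. It is attained by Proposition \ref{apriori} and Vitali's theorem. Replacing $g_U$ by $|g_U|$ in \eqref{gu}, we may take $U\ge0$. The Euler--Lagrange equation is
$$
\int\Phi'(U)h\,dx=2\mu\langle U,h\rangle_m\quad(h\in H_{rad}),\qquad\mu=\frac1{2\beta^*}\int\Phi'(U)U\,dx\ge\frac1\lambda .
$$
So $U=\G f$ with $f\ge0$. This gives $g_U\ge0$ and $U>0$, and \eqref{Gam} gives $\Gamma(U)\ge c/m$.

In proving \eqref{stab} we may assume that its left side is at most $m^{-7}\vv$. Let $u^\perp$ be the component of $u$ orthogonal to $\varphi$. By \eqref{ap1} and Lemma \ref{gap}, $\|u^\perp\|_m^2$ and $\|U^\perp\|_m^2$ are at most $C\beta^*/m$. Choose the sign of $u$ so that $\int u\varphi>0$, and set $h:=u-U$. As $u$ and $U$ lie on the same sphere, $\|h\|_m^2\le2\|h^\perp\|_m^2$ and $2\langle U,h\rangle_m=-\|h\|_m^2$. Taylor's formula, \eqref{ap2} and $\lambda[h]^2\le2\|h\|_m^2$ give
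$$
\int\Phi(u)-\int\Phi(U)\le-\mu\|h\|_m^2+\|h\|_0^2+\int\big(\Psi''(u)+\Psi''(U)\big)h^2\le\big(-cm^{-6}+C\vartheta^m\big)\frac{\|h\|_m^2}\lambda .\qedhere
$$
\end{proof}

\begin{prop}\label{class}
Up to translations, the extremals for $\Sigma$ are $\pm W_U$.
\end{prop}
\begin{proof}
Let $W$ be an extremal. By Proposition \ref{big} we may assume that $W=W_u=8c_nu'''(\rho)[x^{\otimes3}]_\circ$, with $u\in H^m(\R^n)$ radial. The open set $\{\rho>0:(u''',\dots,u^{(m-1)})\ne0\}$ agrees a.e.\ with $\{u'''\ne0\}$. For each of its components $I=(a,b)$, let $u_I$ be the function which vanishes for $\rho\ge b$ and satisfies $u_I'''=1_Iu'''$. Put
$$
v_I:=b^m-a^m,\qquad e_I:=\|u_I\|_m^2/\beta^*,\qquad\text{so that }\sum v_I=1 .
$$
The variation $W+tW_{u_I}$ does not enlarge $\{W\ne0\}$, and $\langle u,u_I\rangle_m=\beta^*e_I$ by \eqref{radnorm}. So the Lagrange multiplier rule and Proposition \ref{apriori} give
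\begin{equation}\label{ELI}
\int\Phi'(u)u_I\,dx=e_I\int\Phi'(u)u\,dx\asymp e_I\vv .
\end{equation}
By convexity and \eqref{scale}, $\Sigma-\int\Phi'(u)u_I\le\int\Phi(u-u_I)\le(1-v_I)\Sigma$. Hence $v_I\le Ce_I$.

\emph{Step 1: outer components are not thin.} Suppose that $b\ge\frac12$ and $\delta:=(b-a)/a\le1$. Taylor's formula at $b$ and the Cauchy--Schwarz inequality give
$$
\sup|u_I|\le b^3\sup_I|u'''|\le\frac{b^3(b-a)^{m-4}}{(m-4)!}\int_I|u^{(m)}|\,d\rho\le Cm^3\delta^{m-4}(m\delta e_I)^{1/2}.
$$
Moreover $b^m\delta\le2v_I\le2$. With \eqref{vbound} this yields $\|u_I\|_0^2\le(C\delta)^me_I\vv$. If $C\delta\le1$, interpolation with $\|u_I\|_m^2=\lambda e_I\vv$ gives $[u_I]^2\le2(C\delta)^{cm}e_I\vv$. Then \eqref{ELI} and \eqref{ap2} imply $e_I\le C(C\delta)^{cm}$. Thus
$$
4^{-m}\delta\le v_I\le C(C\delta)^{cm},
$$
which forces $\delta\ge\delta_0$, for an absolute $\delta_0>0$.

It follows that only finitely many components have $b\ge\frac12$. There is at least one, since $\sum v_I=1$. Let $(a,b)$ be the last one. Then $\rho_0:=a/b\le1-c$. For $\rho\ge b$ we have $u'''=0$, and so $u=0$ there.

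\emph{Step 2: $a=0$.} Suppose that $a>0$. The function $\tilde u(\rho):=u(b\rho)$ belongs to $H_{rad}$ and has energy $\beta^*$. Since $b^m(1-\rho_0^m)\le1$,
\begin{equation}\label{hole}
\int\Phi(\tilde u)=b^{-m}\Sigma\ge(1-\rho_0^m)\int\Phi(U).
\end{equation}
The condition $\tilde u'''(\rho_0)=0$ says that $g_{\tilde u}$ is orthogonal in $L^2(dt/t)$ to $k(t):=t^{-3}(1-\rho_0/t)_+^{m-4}$. The norm of $k$ on $(0,1)$ is at most $\rho_0^{-3}(1-\rho_0)^{m-4}$. Because $\rho_0\le1-c$, we also have $k\ge c(1-\rho_0)^{m-4}$ on $(e^{-1/m},1)$. Testing $g_{\tilde u}\pm g_U$ against $k$, we get
$$
\|\tilde u\pm U\|_m^2\ge c\,\frac{\beta^*}m\,\rho_0^6\,\Gamma(U)^2\ge c\beta^*m^{-3}\rho_0^6 .
$$
Now \eqref{stab} and \eqref{hole} give $\rho_0^{m-6}\ge cm^{-10}$. This is impossible for large $m$.

Thus $a=0$ and $b=1$. So $u\in H_{rad}$ and $\int\Phi(u)=\Sigma\ge\int\Phi(U)$. By \eqref{stab}, $u=\pm U$.
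\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{FK}]
By scaling we may assume that $|\Omega|=|B|$. By \eqref{K} and Propositions \ref{exist} and \ref{class},
\begin{equation}\label{final}
\sup\Big\{\int\Phi(u)\,dx:u\in H^m_0(\Omega),\ \|u\|_m^2\le\beta^*\Big\}\le\Sigma=\int\Phi(U)\,dx,
\end{equation}
with equality for $\Omega=B$. For $\gamma=\beta/\beta^*$ the left side is $(S_\beta(\Omega)-|\Omega|)/\gamma$. For $\gamma=0$ it is $\beta^*/\lambda_1(\Omega)$. This proves both inequalities, and shows that $\lambda=\lambda_1(B)$.

Suppose that equality holds in \eqref{final}. The embedding $H^m_0(\Omega)\subseteq L^2(\Omega)$ is compact. So the supremum is attained, by Proposition \ref{apriori} and Vitali's theorem. For every maximizer $u$, the field $W_u$ is an extremal for $\Sigma$, and hence $u=\pm U(\cdot-x_0)$. As $U>0$ in $B$, the set $\Omega$ agrees with $x_0+B$ up to a null set. If $\Omega=B$, then $x_0=0$, and the second statement of Theorem \ref{main} holds with $u_\beta=U/\sqrt{\beta^*}$.

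Finally, \eqref{ap1} gives $\vv\le\Sigma=\|U\|_0^2+\int\Psi(U)\le(1+C\vartheta^m)\vv$. This is the third statement.
\end{proof}

\appendix
\section{Appendix: Some estimates for spherical harmonics}
Put $z:=l+m-1+i\tau$ and $R_\sigma:=P_\sigma/P_{\sigma-1}$, and omit $\tau$ from the notation. For $\sigma\ge1$ we have $P_\sigma=\prod_{j=0}^{\sigma-1}|y_j|^2$, where $y_j:=z+1-\sigma+2j$. Therefore
\begin{equation}\label{A1}
P_\sigma(l\pm1)=|z\pm\sigma|^2P_{\sigma-1}(l),\qquad R_\sigma R_{\sigma+1}=|z^2-\sigma^2|^2,\qquad\frac{|z^2-\sigma^2|}{R_\sigma}=\prod_{j=0}^{\sigma-1}|1-y_j^{-2}| .
\end{equation}

\begin{lemma}\label{ratio}
Let $1\le\sigma\le m-2$ and $b_\sigma:=|z|^2-\sigma(\sigma-1)$. Then $R_\sigma\asymp|z^2-\sigma^2|$ and
$$
R_\sigma-b_\sigma\ge\max\Big\{0,\ \frac{2\sigma^2\tau^2}{|z^2-\sigma^2|}-Cn\Big\}.
$$
\end{lemma}
\begin{proof}
We have $|y_j|\ge2$ and $|y_j|\ge c(|z-\sigma|+j)$. Hence $\sum|y_j|^{-2}\le C\sigma/|z^2-\sigma^2|\le C$. By \eqref{A1}, $R_\sigma\asymp|z^2-\sigma^2|$ and $R_\sigma\ge|z^2-\sigma^2|-Cn$. Next,
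$$
|z^2-\sigma^2|^2=(|z|^2-\sigma^2)^2+4\sigma^2\tau^2=b_\sigma b_{\sigma+1}+\sigma^2(1+4\tau^2).
$$
The first equality gives $|z^2-\sigma^2|\ge|z|^2-\sigma^2+2\sigma^2\tau^2/|z^2-\sigma^2|$, which proves one of the two lower bounds. The second equality and \eqref{A1} give $R_2\ge b_2$ (as $R_1=b_1$) and
$$
\frac{R_{j+2}}{R_j}=\frac{b_{j+1}b_{j+2}+(j+1)^2(1+4\tau^2)}{b_jb_{j+1}+j^2(1+4\tau^2)}\ge\frac{b_{j+2}}{b_j},\qquad1\le j\le m-4,
$$
because $0<b_{j+2}\le b_j$. By induction, $R_\sigma\ge b_\sigma$.
\end{proof}

Let $\eta$ be a harmonic homogeneous polynomial of degree $l$. On $\Sp$ the field $\theta\eta$ is the sum of a part $(\theta\eta)_+$ of degree $l+1$ and of the part $(\theta\eta)_-=\nabla\eta/(2l+n-2)$ of degree $l-1$. Since $T\eta=\nabla\eta-l\theta\eta$,
\begin{equation}\label{Teta}
T\eta=-l\,(\theta\eta)_++(l+n-2)(\theta\eta)_- .
\end{equation}

\begin{proof}[Proof of Proposition \ref{contr}]
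Fix $\tau$ in \eqref{mellin}. For fields on $\Sp$, let $|\cdot|$ be the $L^2$ norm. Let $\|\cdot\|$ and $\|\cdot\|_*$ be the norms with weights $P_s$ and $1/P_s$ on the harmonic components. Set $D(Z):=\|Z\|^2-\|\iota Z\|^2$. All the forms involved are $O(n)$-invariant, so we may assume that $Z$ lies in one isotypic component. Then all the harmonic degrees which occur are $l+O(1)$ for some $l$.

By Lemma \ref{ratio}, $R_\sigma\asymp\varrho:=(1+l+|\tau|)\Lambda$ for these degrees and for $m-6\le\sigma\le m-2$. The operator $\mathsf E$ acts as $i\tau$. So we must prove that
\begin{equation}\label{A2}
\Big(\frac n\varrho+\frac{n^2\tau^2}{\varrho^2}\Big)\|Z\|^2\le C\,D(Z),\qquad\frac{\tau^2}\varrho\|Z^\top\|^2\le C\,D(Z).
\end{equation}

The first inequality is trivial if $G:=\iota Z$ vanishes. Otherwise we use the decomposition of tangent vector fields on $\Sp$ into pairwise inequivalent irreducible spaces (see \cite{IT}). For each $l\ge1$ there are two. The first consists of the fields $T\eta$, with $\eta$ of degree $l$. The second consists of the harmonic polynomial fields $G$, homogeneous of degree $l$, with $\dv G=0$ and $x\cdot G=0$. Our $G$ lies in one of these spaces. Since $|G|^2=\int Z\cdot\overline{\theta\wedge G}\le\|Z\|\,\|\theta\wedge G\|_*$,
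$$
\|\iota Z\|^2\le\omega\|Z\|^2,\qquad\omega:=\|G\|^2\,\|\theta\wedge G\|_*^2\,/\,|G|^4 .
$$
Let $k:=2l+n-2$. In the first case $\theta\wedge G=L\eta$ has degree $l$. By \eqref{Teta}, the parts of $G$ of degree $l+1$ and $l-1$ carry the fractions $l/k$ and $(l+n-2)/k$ of $|G|^2$. By \eqref{A1},
$$
\omega=\frac{|z|^2+s^2-2s(m-1)}{R_s},\qquad1-\omega=\frac{R_s-b_s+s(2m-1-2s)}{R_s}.
$$
In the second case $G$ has degree $l$. The part of $\theta\wedge G$ of degree $l-1$ is $(\partial_jG_i-\partial_iG_j)/k$, and it carries the fraction $(l+1)/k$ of $|G|^2$. The rest has degree $l+1$. By \eqref{A1},
$$
\omega=\frac{|z|^2+s^2-2s(m-2)}{R_{s+1}},\qquad1-\omega=\frac{R_{s+1}-b_{s+1}+s(2m-5-2s)}{R_{s+1}}.
$$
As $s\le m-3$, the last term in each numerator is at least $s$. This is the reason for using tensors of rank three. Lemma \ref{ratio} gives $1-\omega\ge c(n+n^2\tau^2/\varrho)/\varrho$, which proves the first inequality in \eqref{A2}.

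For the second one, suppose first that $\Lambda\le2n$. The map $\theta\wedge\cdot$ changes the degree by one, and $P_s(l+1)/P_s(l)\le C\Lambda^2/\varrho$. Since $\|\iota Z\|\le\|Z\|$, we get $\|Z^\top\|^2\le Cn^2\varrho^{-1}\|Z\|^2$, and the first inequality in \eqref{A2} applies.

Suppose now that $\Lambda\ge2n$. Then $\varrho\asymp\Lambda^2$. By \eqref{A1} and the proof of Lemma \ref{ratio}, the weights which occur are comparable to $P_s(l)$ and equal to $P_s(l)(1+O(n/\Lambda))$. The form $D$ is nonnegative and $\iota Z^\top=0$. So the weighted scalar product of $Z$ and $Z^\top$ is at most $D(Z)^{1/2}\|Z^\top\|$ in modulus. This product equals $P_s(l)\big(|Z^\top|^2+O(n/\Lambda)|Z||Z^\top|\big)$. Hence
$$
\|Z^\top\|^2\le C\,D(Z)+Cn^2\varrho^{-1}\|Z\|^2 .
$$
Multiplying by $\tau^2/\varrho\le1$ and using the first inequality in \eqref{A2}, we obtain the second.
\end{proof}

\end{document}
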